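\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\CO}{\mathcal O}
\newcommand{\CG}{\mathcal G}
\newcommand{\CN}{\mathcal N}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gq}{\mathfrak q}
\newcommand{\Qbar}{\overline{\Q}}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\title[Number fields ramified at a single prime]{Wild ramification in number fields ramified at a single prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

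\begin{document}

\begin{abstract}
Let $K$ be a number field, $p$ a prime, and $K_S$ the maximal extension of $K$ unramified outside $p$ and $\infty$. Greenberg asked whether a local Galois group at $p$ injects into $\Gal(K_S/K)$. Over $\Q$, Chenevier and Clozel proved that it does once a second prime is allowed to ramify. We settle the wild part of the question with no second prime, for every $K$ and every $p$. First, the completions of $K_S$ above $p$ have no cyclic extension of degree $p$. Second, a local Galois extension is realised in $K_S$ if and only if its maximal tame subextension is. Third, for every $r$, there are $r$ decomposition groups above $p$ which generate a group whose maximal pro-$p$ quotient is the free product of the local pro-$p$ Galois groups. For $K=\Q$ and $p=2$, the construction starts from the Harbater field. The tame part of the question remains open.
\end{abstract}

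\maketitle

\section{\bf Introduction}

Let $K$ be a number field and $p$ a prime. Let $S$ be a set of places of $K$ containing those above $p$ and $\infty$; the case of interest is that in which $S$ contains nothing else. Let $K_S\subset\Qbar$ be the maximal extension of $K$ unramified outside $S$. Fix an embedding $\iota:\Qbar\hookrightarrow\Qbar_p$, and let $\gp$ be the prime of $K$ that it induces. We obtain a homomorphism
\begin{equation}\label{eq:loc}
\Gal(\Qbar_p/K_\gp)\longrightarrow\Gal(K_S/K).
\end{equation}
Its image is the decomposition group $\Gal(M/K_\gp)$, where $M:=\iota(K_S)\Q_p$ is the union of the completions of the finite subextensions of $K_S$. Greenberg, prompted by a question of Milne, asked whether \eqref{eq:loc} is injective (see \cite{che07}). In other words, does every $p$-adic field embed in a completion of a number field unramified outside $S$? Our first result is the following (Theorem~\ref{thm:closed}).

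\begin{thmA}
The field $M$ has no cyclic extension of degree $p$. In particular, it contains the maximal pro-$p$ extension of $K_\gp$.
\end{thmA}

Chenevier \cite{che07} answered Greenberg's question for split places of CM fields, and Chenevier and Clozel \cite{cc09} for $\Q$ and for totally real fields, provided that $S$ also contains all the places above a second prime $\ell$. Their fields are cut out by $\ell$-adic Galois representations attached to automorphic forms, and the method needs $\ell\ne p$. They single out the case $S=\{p,\infty\}$ as much more delicate \cite[Remarque 5.3]{cc09}. For $p$-extensions, there are results for CM fields under splitting hypotheses at $p$, which go back to Kuz'min and Mukhamedov (see \cite[Chap. X]{nsw}). There are also results of Schmidt \cite{sch07} after $S$ is enlarged, and of Ivanov \cite{iva13} for certain sets of positive density. To our knowledge, none of them applies to $\Q$ with a single ramified prime.

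Since wild inertia is a pro-$p$ group, Theorem~A shows that any obstruction in Greenberg's question is tame (Theorem~\ref{thm:tame}).

\begin{thmB}
A finite Galois extension of $K_\gp$ is contained in $M$ if and only if its maximal tamely ramified subextension is. The map \eqref{eq:loc} is injective if and only if every positive integer prime to $p$ divides the ramification index of $\gp$ in some finite Galois subextension of $K_S/K$.
\end{thmB}

We do not know how to produce this tame ramification, so we do not answer Greenberg's question in full. On the wild side, however, we prove more than Theorem~A: local $p$-extensions can be prescribed independently at any number of primes (Theorem~\ref{thm:free}). For a profinite group $G$, let $G(p)$ be its maximal pro-$p$ quotient.

\begin{thmC}
Let $\CG=\Gal(\Qbar_p/K_\gp)$ and $r\ge1$.
\begin{enumerate}[(i)]
\item Let $P$ be a finite $p$-group, and $\varphi_1,\ldots,\varphi_r:\CG\to P$ homomorphisms. There are a finite subextension $E/K$ of $K_S$, distinct primes $\gp_1,\ldots,\gp_r$ of $E$ above $\gp$ with $E_{\gp_i}=K_\gp$, and a surjection $\Gal(K_S/E)\to P$ which restricts to $\varphi_i$ at $\gp_i$.
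\item There are $r$ primes of $K_S$ above $\gp$ whose decomposition groups generate a closed subgroup $\Gamma$ such that the natural map
$$\CG(p)*\cdots*\CG(p)\longrightarrow\Gamma(p)$$
from the free pro-$p$ product of $r$ copies of $\CG(p)$ is an isomorphism.
\end{enumerate}
\end{thmC}

Part (i) is in the spirit of Moret-Bailly's theorem on Galois extensions with prescribed local behaviour \cite{mb90}, in which the ramification of the new base field is not controlled. Part (ii) is an analogue, with finitely many ramified primes, of Geyer's theorem on free products of decomposition groups in absolute Galois groups \cite{gey78}. Both parts follow from a result on arbitrary embedding problems whose kernel is a $p$-group (Theorem~\ref{thm:embedding}).

Chenevier \cite{che07} points out that global units obstruct an inductive approach by class field theory. Our proof uses the units instead, since their $p$-power roots lie in $K_S$. We first construct an infinite extension of $\Q$, ramified only at $p$ and $\infty$, which embeds in $\Q_p$. Along this extension the rank of the unit group grows while the completion stays fixed. A transcendence theorem of Waldschmidt \cite{wal81} then shows that the $p$-units are dense in a subgroup of finite index of the local multiplicative group. The use of transcendence to obtain density statements of this kind is due to Waldschmidt and Roy (see \cite{roy92}).

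The first step uses class groups of cyclotomic fields. Some step outside the world of $p$-groups is needed, because $2$ is totally ramified in every $2$-extension of $\Q$ unramified outside $2$ and $\infty$. For $p=2$, that step can be taken to be the Harbater field \cite{har94}, which Demb\'el\'e \cite{dem20} encountered in the $2$-torsion of the Jacobian of a Shimura curve while studying Gross's conjecture on fields ramified at one prime.

The paper is organised as follows. Section~\ref{sec:background} collects the results that we quote. In Section~\ref{sec:tower}, we construct the auxiliary extension and prove the density statement. Theorems~A and~B are proved in Section~\ref{sec:decomposition}, and Theorem~C in Section~\ref{sec:embedding}. In Section~\ref{sec:harbater}, we return to the Harbater field.

\section{\bf Background on units and logarithms}\label{sec:background}

All homomorphisms and cocycles on profinite groups are continuous. For a subfield $\Omega\subset\Qbar$, we write $\Omega_\iota:=\iota(\Omega)\Q_p$. For a number field $E$, we let $r_2(E)$ be the number of complex places, and $U_E:=\CO_E[1/p]^\times$ the group of {\it $p$-units}.

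\subsection{Local fields}
Let $L/\Q_p$ be a finite extension. The group $\Gal(\Qbar_p/L)$ is prosolvable and topologically finitely generated \cite[Chap. VII]{nsw}. We put
$$\widehat L:=\varprojlim L^\times/L^{\times p^n}=H^1(L,\Z_p(1)).$$
This is a finitely generated $\Z_p$-module with $\widehat L/p^n=L^\times/L^{\times p^n}$. The logarithm and the valuation identify $\widehat L\otimes_{\Z_p}\Q_p$ with $L\oplus\Q_p$.

\subsection{Global units}\label{subsec:units}
Let $E'/E$ be a Galois extension of number fields with group $\Delta$. By Dirichlet's unit theorem, $\Q\oplus(\CO_{E'}^\times\otimes\Q)$ is the permutation representation of $\Delta$ on the archimedean places of $E'$. Each complex place of $E$ contributes a copy of $\Q[\Delta]$. So, if $r_2(E)\ge1$, then $U_{E'}\otimes\Q$ contains a free $\Q[\Delta]$-module of rank $r_2(E)-1$.

If $E\subset K_S$ and $u\in U_E$, then all the roots of $X^{p^n}-u$ lie in $K_S$. For $K\subset E\subset K_S$, Kummer theory therefore gives an injection
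$$U_E\otimes\Q_p\hookrightarrow H^1(\Gal(K_S/E),\Q_p(1)),$$
which is compatible with localisation.

\subsection{Matrices of logarithms}

\begin{thm}[Waldschmidt]\label{thm:wald}
Let $X$ be an $m\times n$ matrix whose entries are $p$-adic logarithms of algebraic numbers which are $p$-adic units. If the $mn$ entries are linearly independent over $\Q$, then $X$ has rank at least $mn/(m+n)$.
\end{thm}

\begin{proof}
Suppose that the rank is smaller. By the $p$-adic form of the Waldschmidt--Masser theorem (\cite{wal81}; see also \cite{das23}), there are $A\in\GL_m(\Q)$ and $B\in\GL_n(\Q)$ such that $AXB$ has a zero block of size $m'\times n'$, with $m'/m+n'/n>1$. This block is not empty, and each of its entries is a non-trivial rational combination of the entries of $X$.
\end{proof}

\section{\bf A split tower and the density of units}\label{sec:tower}

\subsection{The tower}

\begin{lem}\label{lem:seed}
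There is a number field $F$, unramified outside $p$ and $\infty$, such that $F_\iota=\Q_p$ and $r_2(F)\ge2$.
\end{lem}

\begin{proof}
Let $k\ge2$, and $2d=[\Q(\zeta_{p^k}):\Q]$. Let $H$ be the Hilbert class field of $\Q(\zeta_{p^k})$, and $A=\Gal(H/\Q(\zeta_{p^k}))$ the class group, of order $h=h^+h^-$. The extension $H/\Q$ is Galois; let $D$ be its decomposition group at $\iota$. The prime $p$ is totally ramified in $\Q(\zeta_{p^k})$, and the prime above it is principal, so it splits completely in $H$. Hence $\Gal(H/\Q)=A\rtimes D$. The field $F:=H^D$ has degree $h$, and $F_\iota=\Q_p$.

The group $A$ acts simply transitively on the embeddings of $F$ in $H$. Let $c$ be a complex conjugation. If $c$ fixes two embeddings $\sigma$ and $a\sigma$, then it commutes with $a$. So $F$ has at most $\#A^c$ real places, where $A^c$ is the group of classes fixed by $c$. Exactly $d+1$ places of $\Q(\zeta_{p^k})^+$ ramify in $\Q(\zeta_{p^k})$. By Chevalley's ambiguous class number formula \cite[Chap. 13, \S4]{lan90}, this gives $\#A^c\le 2^dh^+$. Therefore
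$$2r_2(F)\ge h^+(h^--2^d).$$
As $k\to\infty$, we have $\log h^-\sim\frac d2\log p^k$ by \cite[Theorem 4.20]{was97}. So $r_2(F)\ge2$ for $k$ large.
\end{proof}

From now on, we fix any field $F$ as in Lemma~\ref{lem:seed}, and let $\gp_0$ be its prime induced by $\iota$.

\begin{prop}\label{prop:tower}
There is a $\Z_p$-extension $F_\infty=\bigcup_nF_n$ of $F$ in which $\gp_0$ splits completely. It is unramified outside $p$.
\end{prop}

\begin{proof}
By class field theory, the compositum of the $\Z_p$-extensions of $F$ is unramified outside $p$, and its Galois group is $\Z_p^s$ with $s\ge r_2(F)+1\ge3$ \cite[\S13.1]{was97}. The decomposition group at $\gp_0$ is a quotient of $\widehat{\Q}_p$, so its rank is at most $2$. Hence there is a surjection $\Z_p^s\to\Z_p$ which kills it.
\end{proof}

In particular, $F_\infty\subset K_S$. We will use the tower through the following property: {\it if $E/F$ is finite, then every prime of $E$ above $\gp_0$ splits completely in $EF_n$, and $[EF_n:F]\ge p^n$.}

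\subsection{Density}

\begin{lem}\label{lem:independent}
Let $E/F$ be a finite extension, and $\Sigma\subset\Hom_F(E,\Qbar)$ a set of $m\ge1$ embeddings. If $[E:F]>m^5$, there are units $u_1,\ldots,u_{m^2}\in\CO_E^\times$ such that the $m^3$ numbers $\sigma(u_j)$, $\sigma\in\Sigma$, are multiplicatively independent.
\end{lem}

\begin{proof}
Let $t=[E:F]$. Choose an embedding $\Qbar\subset\C$ which is not real on $F$. The complex conjugate of an $F$-embedding of $E$ is then never an $F$-embedding. So the $t$ elements of $\Hom_F(E,\Qbar)$ define $t$ distinct archimedean places of $E$.

The group $\Gal(\Qbar/F)$ acts transitively on this set. If $B$ is a subset with fewer than $m^4$ elements, the average of $\#(g\Sigma\cap B)$ over $g$ is $m\#B/t<1$, so some translate $g\Sigma$ misses $B$. By induction, we find $m^3$ pairwise disjoint translates. We label them $g_{\tau,k}\Sigma$, with $\tau\in\Sigma$ and $1\le k\le m^2$.

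Their union $B$ has $m^4<t$ elements, so it omits at least one archimedean place. By Dirichlet's theorem, the map $u\mapsto(\log|\beta(u)|)_{\beta\in B}$ sends $\CO_E^\times\otimes\Q$ onto a dense subset of $\R^B$. We can therefore choose $u_1,\ldots,u_{m^2}\in\CO_E^\times\otimes\Q$ so that the square matrix
$$\bigl(\log|g_{\tau,k}\,\sigma(u_j)|\bigr)_{(\tau,k),\,(\sigma,j)}$$
is close to the identity, hence invertible. After clearing denominators, the $u_j$ are units and the matrix is still invertible.

Suppose that $\prod\sigma(u_j)^{a_{\sigma,j}}=1$. Applying each $g_{\tau,k}$ and taking absolute values, we see that the vector $(a_{\sigma,j})$ is in the kernel of this matrix. So it is zero.
\end{proof}

\begin{thm}\label{thm:density}
Let $E/F$ be a finite extension, and $T$ a non-empty set of primes of $E$ above $\gp_0$. Let $m=\sum_{\gq\in T}[E_\gq:\Q_p]$. If $[E:F]>m^5$, then the map
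$$U_E\otimes\Z_p\longrightarrow\bigoplus_{\gq\in T}\widehat E_\gq$$
has finite cokernel.
\end{thm}

\begin{proof}
There are $m$ embeddings $E\to\Qbar_p$ which induce a prime in $T$. Since $F_{\gp_0}=\Q_p$, they all agree with $\iota$ on $F$. So they are the maps $\iota\sigma$, where $\sigma$ runs over a subset $\Sigma\subset\Hom_F(E,\Qbar)$ of size $m$.

Choose units $u_j$ as in Lemma~\ref{lem:independent}. A $p$-adic unit has logarithm zero only if it is a root of unity. Hence the entries of the $m\times m^2$ matrix $(\log_p\iota\sigma(u_j))$ are linearly independent over $\Q$. By Theorem~\ref{thm:wald}, its rank is at least
$$\frac{m^3}{m+m^2}>m-1.$$
So its rank is $m$, which means that the logarithms of the $u_j$ span $\bigoplus_{\gq\in T}E_\gq$ over $\Q_p$.

Finally, for $\gq\in T$, a generator of a principal power of $\gq$ is a $p$-unit whose valuation is non-zero at $\gq$ only. Therefore the map in the statement becomes surjective after tensoring with $\Q_p$.
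\end{proof}

\section{\bf The decomposition group at $p$}\label{sec:decomposition}

\subsection{Local $p$-extensions}
Theorem~A is the case $\Omega=K_S$ of the following result.

\begin{thm}\label{thm:closed}
Let $\Omega\subset\Qbar$ be a field which contains $F_\infty$, and which contains all the $p$-th roots of each of its $p$-units. Then $\Omega_\iota$ has no cyclic extension of degree $p$.
\end{thm}

\begin{proof}
A root of a $p$-unit is a $p$-unit, so $\Omega$ contains all the $p$-power roots of its $p$-units. In particular, it contains $\mu_p$. By Kummer theory, it is enough to show that every $x\in\Omega_\iota^\times$ is a $p$-th power in $\Omega_\iota$.

Choose a number field $E$ with $F\subset E\subset\Omega$ and $x\in L:=E_\iota$. Replacing $E$ by $EF_n$ does not change $L$. So we may assume that $[E:F]>[L:\Q_p]^5$. By Theorem~\ref{thm:density}, there is an $a\ge0$ such that $x^{p^a}$ is in the image of $U_E\otimes\Z_p$ in $\widehat L$. Reducing modulo $p^{a+1}$-th powers, we find $u\in U_E$ and $y\in L^\times$ with
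$$\iota(u)=(xy^p)^{p^a}.$$
Any $p$-th root of $xy^p$ is a root of $X^{p^{a+1}}-\iota(u)$, so it lies in $\iota(\Omega)$. Hence $x$ is a $p$-th power in $\Omega_\iota$.
\end{proof}

\begin{rem}\rm
With $F$ as constructed in Lemma~\ref{lem:seed}, the theorem applies to the maximal prosolvable extension of $\Q$ unramified outside $p$ and $\infty$. So every $p$-extension of $\Q_p$ is realised by a {\it solvable} number field whose discriminant is, up to sign, a power of $p$.
\end{rem}

\subsection{Reduction to tame ramification}
Let $\CN=\Gal(\Qbar_p/M)$ be the kernel of \eqref{eq:loc}. Theorem~A says that $\CN$ has no non-trivial pro-$p$ quotient.

\begin{thm}\label{thm:tame}
We have the following.
\begin{enumerate}[(i)]
\item A finite Galois extension of $K_\gp$ is contained in $M$ if and only if its maximal tamely ramified subextension is.
\item A representation $\rho:\Gal(\Qbar_p/K_\gp)\to\GL_n(\Qbar_p)$ factors through $\Gal(M/K_\gp)$ if and only if its semisimplified reduction does.
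\item The group $\CN$ is the closed normal subgroup generated by two elements, each of profinite order prime to $p$.
\item The group $\CN$ is trivial if and only if every positive integer prime to $p$ divides the ramification index of $\gp$ in some finite Galois subextension of $K_S/K$.
\end{enumerate}
\end{thm}

\begin{proof}
In (i) and (ii), one implication is clear. For the other, the hypothesis says that the image of $\CN$ is a pro-$p$ group, so this image is trivial.

Let $\mathcal T$ be the tame quotient of $\Gal(\Qbar_p/K_\gp)$, and $I\simeq\prod_{\ell\ne p}\Z_\ell$ its inertia subgroup. Thus $\mathcal T/I\simeq\widehat\Z$.

For (iii), the prosolvable group $\CN$ has a Hall subgroup $B$ for the set of primes different from $p$. It meets wild inertia trivially, so it embeds in $\mathcal T$, and is topologically generated by two elements. The quotient of $\CN$ by the normal closure of $B$ is a pro-$p$ group, hence trivial.

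For (iv), the condition is clearly necessary. Assume that it holds, and let $\overline\CN$ be the image of $\CN$ in $\mathcal T$. The order of $I/(I\cap\overline\CN)$ is divisible by every positive integer prime to $p$, so $I\cap\overline\CN=1$. Both subgroups are normal, so they commute. Now $\mathcal T/I$ acts faithfully on $I$, because the norm $q$ of $\gp$ has order $n$ modulo $q^n-1$ for every $n$. It follows that $\overline\CN\subset I$, so $\overline\CN=1$. Therefore $\CN$ is a pro-$p$ group, hence trivial.
\end{proof}

\section{\bf Embedding problems and free products}\label{sec:embedding}

\subsection{Marked fields}
A {\it marked field} consists of a number field $E$ with $KF\subset E\subset K_S$, distinct primes $\gp_1,\ldots,\gp_r$ of $E$ above $\gp_0$, and a choice of decomposition maps
$$j_i:\CG_i:=\Gal(\overline{E}_{\gp_i}/E_{\gp_i})\longrightarrow G:=\Gal(K_S/E).$$
Each $j_i$ is determined by $\gp_i$ up to conjugation. For $g\in G$, we write ${}^g j_i$ for the map $x\mapsto g\,j_i(x)g^{-1}$.

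Suppose that an open subgroup $G'\subset G$ contains the images of ${}^{g_1}j_1,\ldots,{}^{g_r}j_r$. Then its fixed field has a prime above each $\gp_i$ with the same completion as $\gp_i$, and the maps ${}^{g_i}j_i$ make it a marked field. This applies to $EF_n$, with all $g_i=1$.

We let $m=\sum_i[E_{\gp_i}:\Q_p]$. We fix a finite set of topological generators for each $\CG_i$, and let $b$ be their total number. Neither $m$ nor $b$ changes when we pass to $G'$.

\subsection{Prescribing cocycles}
Theorem~\ref{thm:density} lets us prescribe local cohomology classes. The next lemma shows that, after conjugating the $j_i$, we can prescribe the cocycles themselves.

\begin{lem}\label{lem:cocycle}
Let $E$ be a marked field, and $E'/E$ a finite Galois subextension of $K_S$ with group $\Delta$. Assume that
$$[E:F]>b+(m\,\#\Delta)^5.$$
Let $V=\Q_p[\Delta](1)$, and $G_0=\Gal(K_S/E'(\mu_{p^\infty}))$. Given cocycles $z_i:\CG_i\to V$, there are a cocycle $c:G\to V$ and elements $g_i\in G_0$ such that $c\circ{}^{g_i}j_i=z_i$ for all $i$.
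\end{lem}

\begin{proof}
By Shapiro's lemma, $H^1(G,V)$ contains $U_{E'}\otimes\Q_p$, and
$$H^1(\CG_i,V)=\bigoplus_{\gq\mid\gp_i}\widehat{E'_\gq}\otimes_{\Z_p}\Q_p.$$
The primes of $E'$ above the $\gp_i$ have total local degree $m\,\#\Delta$. By Theorem~\ref{thm:density}, the map $H^1(G,V)\to\bigoplus_iH^1(\CG_i,V)$ is surjective. So there are a cocycle $c_1:G\to V$ and vectors $v_i\in V$ such that
\begin{equation}\label{eq:c1}
c_1(j_i(x))=z_i(x)+xv_i-v_i\qquad(x\in\CG_i).
\end{equation}

We claim that there is a cocycle $c_0:G\to V$ which vanishes on every $j_i(\CG_i)$, and such that $c_0(G_0)$ spans $V$.

The semisimple algebra $\Q_p[\Delta]$ acts on $V$ by right multiplication. This commutes with $G$, so it also acts on cocycles and on cohomology. We have $r_2(E)\ge2[E:F]\ge b+2$. By \S\ref{subsec:units}, $H^1(G,V)$ contains a free $\Q_p[\Delta]$-module of rank $b+1$. Lift it to a free module $W$ of cocycles. Evaluation at the images of the $b$ chosen generators is a $\Q_p[\Delta]$-linear map $W\to V^b$, and $V^b$ is free of rank $b$. By semisimplicity, the kernel contains a free module of rank one. Let $c_0$ be a generator of it. Then $c_0$ vanishes on every $j_i(\CG_i)$.

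The group $G/G_0\subset\Delta\times\Z_p^\times$ has a central element which acts on $V$ by a scalar different from $1$. So $H^1(G/G_0,V)=0$, and restriction embeds $H^1(G,V)$ in $\Hom(G_0,V)$. The span of $c_0(G_0)$ is stable under $G$, so it is a left ideal of $\Q_p[\Delta]$. If it were proper, it would be killed on the right by some $e\ne0$. Then $c_0e$ would be a non-zero element of $W$ with trivial cohomology class, which is impossible. This proves the claim.

Choose $h_1,\ldots,h_s\in G_0$ such that the $c_0(h_k)$ form a basis of $V$. Let $\Lambda_0$ be the $\Z_p$-lattice that they generate, and put $c=c_1+p^{-t}c_0$. For $t$ large, the vectors
$$p^tc(h_k)=c_0(h_k)+p^tc_1(h_k)$$
also form a basis of $\Lambda_0$. The restriction of $c$ to $G_0$ is a homomorphism with compact image, so $c(G_0)\supset p^{-t}\Lambda_0$. Increasing $t$ if necessary, we find $g_i\in G_0$ with $c(g_i)=v_i$.

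The cocycle $c$ still satisfies \eqref{eq:c1}. As $g_i$ acts trivially on $V$, we get
$$c(g_i\,j_i(x)\,g_i^{-1})=c(g_i)+c(j_i(x))-x\,c(g_i)=z_i(x).\qedhere$$
\end{proof}

\subsection{Embedding problems}

\begin{thm}\label{thm:embedding}
Let $E$ be a marked field. Let $\pi:P\to Q$ be a surjection of finite groups whose kernel is a $p$-group. Let $\psi:G\to Q$ and $\varphi_i:\CG_i\to P$ be homomorphisms such that $\pi\circ\varphi_i=\psi\circ j_i$. Then there are an open subgroup $G'\subset G$, elements $g_i\in\ker\psi$, and a homomorphism $\varphi:G'\to P$ such that
$$\pi\circ\varphi=\psi|_{G'},\qquad {}^{g_i}j_i(\CG_i)\subset G',\qquad\varphi\circ{}^{g_i}j_i=\varphi_i\quad(1\le i\le r).$$
\end{thm}

\begin{proof}
We argue by induction on $\#\ker\pi$; there is nothing to prove if $\pi$ is injective. Replacing $E$ by $EF_n$, we may assume that
$$[E:F]>b+\bigl(m(p-1)\#Q\bigr)^5.$$
We then replace $Q$ by $\psi(G)$, and $P$ by its preimage, so that $\psi$ is surjective.

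Let $B$ be maximal among the normal subgroups of $P$ properly contained in $\ker\pi$. It is enough to solve the problem for $P/B\to Q$. Indeed, the induction hypothesis then applies to $P\to P/B$ over the new marked field, and the new conjugating elements again lie in $\ker\psi$. So we may assume that $A:=\ker\pi$ is a minimal normal subgroup of $P$. It is then a simple $\F_p[Q]$-module.

Let $E'$ be the field generated by $\mu_p$ and the fixed field of $\ker\psi$. Let $\delta:G\to\Delta:=\Gal(E'/E)$ be the projection. We have $\#\Delta\le(p-1)\#Q$, so Lemma~\ref{lem:cocycle} applies to $E'/E$. Put
$$\Lambda=\Z_p[\Delta](1)\subset V,\qquad R=\Lambda/p\Lambda.$$
Since $\mu_p\subset E'$, the group $G$ acts on $R$ through $\Delta$, and $R$ is isomorphic to the regular representation $\F_p[\Delta]$. Hence the simple module $A$ embeds in $R$, and $H^2(\Delta,R)=0$.

The group $P_\Delta:=P\times_Q\Delta$ is an extension of $\Delta$ by $A$, whose push-out along $A\hookrightarrow R$ splits. So we may regard $P_\Delta$ as a subgroup of $R\rtimes\Delta$, compatibly with the projections to $\Delta$.

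In these terms, the homomorphism $(\varphi_i,\delta\circ j_i):\CG_i\to P_\Delta$ takes the form $(\bar z_i,\delta\circ j_i)$, where $\bar z_i:\CG_i\to R$ is a cocycle. By Shapiro's lemma and Kummer theory, the map $H^1(\CG_i,\Lambda)\to H^1(\CG_i,R)$ is the reduction modulo $p$ of $\bigoplus_{\gq\mid\gp_i}\widehat{E'_\gq}$, so it is surjective. Coboundaries also lift. Therefore $\bar z_i$ is the reduction of a cocycle $z_i:\CG_i\to\Lambda$.

Let $c$ and $g_i$ be given by Lemma~\ref{lem:cocycle}; note that $g_i\in G_0\subset\ker\delta\subset\ker\psi$. Define
$$G':=\{g\in G:\ c(g)\in\Lambda\ \text{ and }\ (c(g)\bmod p,\ \delta(g))\in P_\Delta\}.$$
This is the preimage of an open subgroup of $V\rtimes G$ under the homomorphism $g\mapsto(c(g),g)$. So it is an open subgroup of $G$. Let $\varphi:G'\to P$ be the map $g\mapsto(c(g)\bmod p,\delta(g))$ followed by the projection $P_\Delta\to P$. It is a homomorphism which lifts $\psi$. Finally, we have $c\circ{}^{g_i}j_i=z_i$ and $\delta\circ{}^{g_i}j_i=\delta\circ j_i$. So the image of ${}^{g_i}j_i$ lies in $G'$, and $\varphi\circ{}^{g_i}j_i=\varphi_i$.
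\end{proof}

\subsection{Free products}

\begin{thm}\label{thm:free}
Both assertions of Theorem~C hold.
\end{thm}

\begin{proof}
The prime of $KF$ induced by $\iota$ lies above $\gp$ and $\gp_0$, and its completion is $K_\gp$. It splits completely in $KF_n$, whose degree is unbounded. So, for every $r$, there is a marked field with $r$ marked primes above $\gp$, all with completion $K_\gp$. Each $\CG_i$ is then a copy of $\CG$.

For (i), we lengthen the list $\varphi_1,\ldots,\varphi_r$ by adding, for each $a\in P$, the unramified homomorphism which sends Frobenius to $a$. We apply Theorem~\ref{thm:embedding} to this longer list, with $Q=1$. The resulting map $\varphi$ is surjective and has the required restrictions.

For (ii), let $\Pi$ be the free pro-$p$ product of the groups $\CG_i(p)$. It is finitely generated, so it is the limit of a sequence of surjections of finite $p$-groups $\cdots\to P_2\to P_1\to P_0=1$. Let $\varphi_{i,n}:\CG_i\to P_n$ be the natural maps.

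By applying Theorem~\ref{thm:embedding} repeatedly, we obtain a decreasing sequence of open subgroups $G^{(n)}\subset G$, compatible homomorphisms $\varphi^{(n)}:G^{(n)}\to P_n$ with kernels $J_n$, and elements $h_{i,n}\in G$ such that
$$h_{i,n+1}\in J_nh_{i,n},\qquad\varphi^{(n)}\circ{}^{h_{i,n}}j_i=\varphi_{i,n}.$$
Since $J_{n+1}\subset J_n$, the compact sets $J_nh_{i,n}$ decrease with $n$. Choose $h_i$ in their intersection. For every $n$, the image of ${}^{h_i}j_i$ lies in $G^{(n)}$, and $\varphi^{(n)}\circ{}^{h_i}j_i=\varphi_{i,n}$.

These images are decomposition groups above $\gp$ in $\Gal(K_S/K)$. Let $\Gamma$ be the closed subgroup that they generate. The maps $\varphi^{(n)}$ define a homomorphism $\Gamma(p)\to\Pi$. Its composite with the natural surjection $\Pi\to\Gamma(p)$ is the identity on each factor of $\Pi$. So that surjection is an isomorphism.
\end{proof}

\begin{cor}\label{cor:completions}
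Let $L_1,\ldots,L_r$ be finite subextensions of the maximal pro-$p$ extension of $\Q_p$. There is a number field, unramified outside $p$ and $\infty$, with $r$ distinct primes above $p$ whose completions are isomorphic to $L_1,\ldots,L_r$.
\end{cor}

\begin{proof}
Let $P_i$ be the Galois group of the normal closure of $L_i$, and $B_i$ the subgroup fixing $L_i$. Apply Theorem~C(i) with $K=\Q$, $P=\prod_iP_i$, and $\varphi_i$ the natural map onto the $i$-th factor. The fixed field of $\prod_iB_i$ has a prime above $\gp_i$ with completion $L_i$.
\end{proof}

\section{\bf The prime $2$ and the Harbater field}\label{sec:harbater}

Let $K=\Q$ and $p=2$. The maximal pro-$2$ extension of $\Q$ unramified outside $2$ and $\infty$ has Frattini quotient $\Gal(\Q(\zeta_8)/\Q)$. Inertia at $2$ surjects onto this quotient, so $2$ is totally ramified in the whole extension. Thus $2$-extensions of $\Q$ with this ramification do not even realise the unramified quadratic extension of $\Q_2$. We now show that a single step of degree $17$ is enough to realise all $2$-extensions of $\Q_2$.

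Let $\beta=i(\zeta_{64}+\zeta_{64}^{-1})$. The field $\Q(\beta)$ is a cyclic CM field of degree $16$ and class number $17$. Its Hilbert class field is the {\it Harbater field} $N$, and
$$\Gal(N/\Q)\simeq\Z/17\Z\rtimes(\Z/17\Z)^\times$$
(see \cite{har94} and \cite[\S\S5.2 and 6]{dem20}).

\begin{prop}
Let $\Omega$ be the maximal pro-$2$ extension of $N$ unramified outside $2$. Then $\Omega_\iota$ is the maximal pro-$2$ extension of $\Q_2$.
\end{prop}

\begin{proof}
The prime $2$ is totally ramified in $\Q(\beta)$, and the prime above it is generated by $\beta$, so it splits completely in $N$. The decomposition group at $\iota$ in $\Gal(N/\Q)$ therefore has order $16$. Its fixed field $F$ has degree $17$, and $F_\iota=\Q_2$.

Complex conjugation acts on the embeddings of $F$ as an involution $x\mapsto a-x$ of $\Z/17\Z$, which has exactly one fixed point. So $r_2(F)=8$, and $F$ satisfies the conclusion of Lemma~\ref{lem:seed}.

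The field $\Omega$ contains the corresponding tower $F_\infty$, and the square roots of its $2$-units. By Theorem~\ref{thm:closed}, $\Omega_\iota$ has no quadratic extension. On the other hand, $\Omega$ is Galois over $\Q$ and $[N_\iota:\Q_2]=16$, so $\Omega_\iota$ is a pro-$2$ extension of $\Q_2$. Hence it is the maximal one.
\end{proof}

\begin{rem}\rm
By Theorem~B, Greenberg's question for $S=\{2,\infty\}$ is now equivalent to the following one. Given an odd integer $e\ge1$, is there a number field unramified outside $2$ and $\infty$ with a ramification index divisible by $e$? Our method does not reach this, because adjoining all the $e$-th roots of a $2$-unit introduces ramification at the primes dividing $e$.
\end{rem}

\end{document}
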